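\documentclass[letterpaper,12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem{notation}{Notation}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Murphy's law for four commuting matrices}
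\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the schemes of $r$-tuples of commuting matrices realize every singularity type of finite type over $\Z$ if and only if $r\geq 4$. The same holds for the Hilbert schemes of points of $\Aff^r$. A weaker statement, up to retraction, was known for $r\geq 16$. In particular, for every prime $p$ there are four commuting matrices in characteristic $p$ that do not lift to characteristic zero. We close with two conjectures on three matrices.
\end{abstract}
\maketitle

\section{Introduction and preliminaries}

This paper determines how many commuting matrices are needed before all singularities appear. We begin with the definitions.

Let $X_1,\ldots,X_r$ be $n\times n$ matrices of indeterminates over $\Z$, and let $C_{r,n}$ be the scheme defined by the entries of all the commutators $X_iX_j-X_jX_i$. Let $H_{r,n}$ be the Hilbert scheme of $n$ points of $\Aff^r_\Z$. The open subscheme $U_{r,n}\subset C_{r,n}\times\Aff^n$ of tuples with a cyclic vector is smooth over $C_{r,n}$, and it is a principal $GL_n$-bundle over $H_{r,n}$, see \cite{JS22}.

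\begin{definition}[\cite{V06}]
Two pointed schemes of finite type over $\Z$ have the same \emph{singularity type} if a third pointed scheme maps smoothly to both. A collection of schemes satisfies \emph{Murphy's law} if every singularity type occurs on one of its members.
\end{definition}

Thus every type that occurs on $H_{r,n}$ also occurs on $C_{r,n}$. For two matrices the known results are positive.

\begin{theorem}[\cite{MT55}, \cite{G61}]\label{MT}
Over a field, $C_{2,n}$ is irreducible.
\end{theorem}

\begin{theorem}[\cite{K18}]
Over a field, the scheme of pairs of matrices with diagonal commutator is reduced. For $n=3$ and in positive characteristic, this scheme and its components are $F$-pure.
\end{theorem}

\begin{theorem}[\cite{SY26}]
Over a field of characteristic $0$ or $p>n$, the scheme $C_{2,n}$ is normal and Cohen--Macaulay.
\end{theorem}

For more matrices the situation is worse. J.~Jelisiejew and K.~\v{S}ivic \cite{JS22} found a generically nonreduced component of $C_{4,8}$. R.~Vakil \cite{V06} proved Murphy's law for many moduli spaces but left the Hilbert scheme of points open, and D.~Erman \cite{E12} proved it for the loci of homogeneous ideals. The strongest result in the literature known to us is the following; see \cite{RS26} for a recent account.

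\begin{theorem}[\cite{J20}]\label{Jel}
The schemes $H_{16,n}$ satisfy Murphy's law up to retraction. That is, every singularity type occurs on a retract of an open subscheme of some $H_{16,n}$.
\end{theorem}

Let us first see why $r\leq 3$ must be excluded. Let $Y=\Spec\Z[a,b]/(a,b)^2$, pointed at its generic point, and suppose that its type occurs on $C_{r,n}$. Then $C_{r,n}\otimes\Q$ has a nonempty open subset that is nowhere reduced. This is impossible for $r\leq 2$, by Theorem \ref{MT} and because $C_{2,n}$ is smooth where $X_1$ has distinct eigenvalues.

For $r=3$ we use the familiar fact that $C_{3,n}$ is the critical scheme of $\tr X_1[X_2,X_3]$. Passing to a $\overline{\Q}$-point of a common smooth cover, we find that $\overline{\Q}[[a,b,t_1,\ldots,t_k]]/(a,b)^2$ is, for some $k$, the Jacobian ring of a power series $\Phi$. By the splitting lemma we may assume that $\Phi$ has order at least $3$. In suitable linear coordinates, the partial derivatives of its cubic part $\Phi_3$ then span $\langle a^2,ab,b^2\rangle$. They are all killed by $\partial/\partial t_i$, so $\partial\Phi_3/\partial t_i$ has zero gradient and vanishes. Only two nonzero partial derivatives remain, a contradiction.

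Hence Murphy's law fails for $r\leq3$. Our main result says that it holds in every other case.

\begin{theorem}\label{Main}
Fix $r\geq 1$. The following are equivalent.
\begin{enumerate}
\item The schemes $C_{r,n}$, $n\geq 1$, satisfy Murphy's law.
\item The schemes $H_{r,n}$, $n\geq 1$, satisfy Murphy's law.
\item $r\geq 4$.
\end{enumerate}
\end{theorem}

Applying this to $\Spec\Z/p^e$ gives the following.

\begin{cor}
For every prime $p$ and every $e\geq1$, some $C_{4,n}$ and some $H_{4,n}$ have a component whose generic local ring has characteristic $p^e$. In particular, there is a finite $\overline{\mathbb F}_p$-algebra with four generators that has no flat lift to a local domain of characteristic zero.
\end{cor}

In the same way, any combination of reducedness, normality, Cohen--Macaulayness and $F$-purity, or of their failure, that occurs at a point of a scheme of finite type over $\mathbb F_p$ also occurs for four commuting matrices. We obtain no useful bound on $n$.

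Here is the plan. In Section 2 we realize every singularity by two families of skew lines in $\PP^3$. In Section 3 we encode the lines in a graded module on a complete intersection curve in $\Aff^4$. In Section 4 we show that the only tangent vectors of negative degree are the translations. In Section 5 we show that the deformations of nonnegative degree are smooth over the deformations of the lines. It is this last step that gives a smooth morphism instead of a retraction.

The use of trivial negative tangents is due to Jelisiejew \cite{J19}, \cite{J20}. Generic graded ideals with few negative tangents go back to \cite{IE78} and are studied in \cite{GGGL}. Placing a finite scheme on a complete intersection curve is an idea from linkage \cite{PS74} and from the theory of the Abel map \cite{AK80}.

\section{Configurations of skew lines}

In this section we move Mn\"ev's universality theorem from the plane to $\PP^3$. We use it in the following form.

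\begin{theorem}[\cite{M88}, \cite{L03}, \cite{LV13}]\label{Mnev}
Consider the schemes over $\Z$ that parametrize finitely many distinct points and distinct lines in $\PP^2$, where each point is required either to lie or not to lie on each line. These schemes satisfy Murphy's law.
\end{theorem}

In \cite{LV13} four of the points are fixed to be a projective frame. This only removes a factor $PGL_3$.

\begin{definition}
A \emph{skew configuration} over an algebraically closed field is a pair $(\cM,\cL)$ of disjoint nonempty finite sets of lines in $\PP^3$, such that two lines from the same set never meet. For $\ell\in\cL$ and $m\in\cM$, write $\ell\sim m$ if they meet. The \emph{incidence scheme} $\cX\subset\Gr(2,4)_\Z^{\cM\sqcup\cL}$ is defined by the Pl\"ucker incidence equations of the pairs $\ell\sim m$. It is pointed by the configuration itself.
\end{definition}

\begin{lem}\label{Lines}
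Every singularity type is that of the incidence scheme of a skew configuration.
\end{lem}
\begin{proof}
Take a plane configuration over an algebraically closed field $K$ that has the given type. After a projective transformation, there are affine coordinates $(s,t)$ in which the points are finite, have distinct $s$-coordinates and have distinct $t$-coordinates, and in which each line $L$ has an equation $t=a_Ls+b_L$ with $a_L\neq0$.

Write $\PP^3=\PP(K^2\oplus K^2)$, and let $m_0,m_\infty$ be the lines given by the two summands. The scheme of lines that meet both is $m_0\times m_\infty=\PP^1\times\PP^1$. Let $\cL$ consist of the line $\ell_\infty$ corresponding to $(\infty,\infty)$ and the lines corresponding to the given points $(s,t)$. These are pairwise disjoint.

A line disjoint from $m_0$ and $m_\infty$ is the graph of some $\gamma\in GL_2$, and it meets the line $(s,t)$ exactly when $\gamma(s)=t$. Let $\cM$ consist of $m_0$, $m_\infty$ and the graphs of
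$$\gamma_L=c_L\begin{pmatrix}a_L&b_L\\0&1\end{pmatrix},\qquad c_L\in K^\times \text{ general}.$$
These are pairwise disjoint, because $\det(\gamma_L-\gamma_{L'})=(c_La_L-c_{L'}a_{L'})(c_L-c_{L'})\neq 0$.

The orbit map of $GL_4$ to the scheme of incident triples $(m_0,m_\infty,\ell_\infty)$ is smooth, so we may keep this triple fixed. The incidences with $\ell_\infty$ then say that the $\gamma_L$ are upper triangular. The remaining equations are $c_L(a_Ls+b_L-t)=0$. Locally this is the product of the plane incidence scheme and a torus.
\end{proof}

\section{A flag attached to a configuration}

In this section we construct a finite set $\Gamma\subset\Aff^3$ and a flag in the space of functions on $\Gamma$.

\begin{notation}
Fix a skew configuration over $K_0$, and put $\alpha=|\cM|$, $\beta=|\cL|$. Let $K$ be an algebraically closed extension of $K_0$ of infinite transcendence degree. \emph{Generic} choices are algebraically independent over everything chosen before.

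Choose coordinates $x,x_1,x_2,x_3$ over $K_0$ so that the plane $x=0$ contains none of the lines and none of their intersection points. Put $y_a=x_a/x$, and assume that $t=y_1$ is nonconstant on every line. Let $S_j$ be the space of polynomials in $y_1,y_2,y_3$ of degree at most $j$, with $S_j=0$ for $j<0$.

For each line fix two equations $\lambda_1,\lambda_2\in S_1$ over $K_0$. For $\ell\in\cL$ we also write $\lambda_\ell$ for its first equation, and we choose it to be nonconstant on every $m\sim\ell$. Note that if two lines are disjoint in $\PP^3$, then the equations of one restrict to a basis of the affine functions on the other.

Let $\varphi$ be the integer with $21\leq\varphi\leq27$ for which $c=6\alpha+4\beta+\varphi$ is divisible by $7$. Choose generic subsets
$$Z_\ell\subset\ell,\quad |Z_\ell|=4,\qquad\qquad Z_m\subset m,\quad |Z_m|=c-4(\alpha-1)-2\beta,$$
and let $T$ be their union. Put $\kappa=c+7|T|$ and $\rho=8\kappa^2$. Let $d\geq2\rho$ be a multiple of $7$, and put $N=(d^3-c)/7$.
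\end{notation}

\begin{lem}\label{CI}
Let $f_1,f_2,f_3\in S_d$ be generic among the polynomials that vanish on $T$. Their homogenizations define a reduced set $\Gamma\subset\Aff^3$ of $d^3$ points. Any $\rho$ points of $\Gamma\setminus T$ have algebraically independent coordinates over $K_0(T)$.
\end{lem}
\begin{proof}
A subscheme of $\PP^3$ of length at most $d+1$ imposes independent conditions on forms of degree $d$. So $k\leq\rho$ common zeros outside $T$ place $(f_1,f_2,f_3)$ in a subspace of codimension $3k$, defined over the field that they generate over $K_0(T)$. This field must therefore have transcendence degree $3k$ over $K_0(T)$. In particular, no common zero lies at infinity. A singular Jacobian matrix at a common zero would be one further condition, and the same count excludes it.
\end{proof}

No nonzero element of $S_{d-1}$ vanishes on $\Gamma$. By the Cayley--Bacharach theorem \cite{EGH96}, an element of $S_{3d-4}$ that vanishes at all points of $\Gamma$ but one vanishes on $\Gamma$.

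Let $V$ be the space of functions $\Gamma\to K$. Polynomials act on $V$ as diagonal matrices. For $Z\subset\Gamma$, let $V_Z$ be the subspace of functions supported on $Z$, let $1_Z$ be the characteristic function of $Z$, and put $e_p=1_{\{p\}}$. We also write $S_j$ for its image in $V_Z$. A \emph{block} is a set of seven points of $\Gamma$, at most one of which lies in $T$.

\begin{lem}\label{Block}
Let $B$ be a block and $\sigma\in V_B$.
\begin{enumerate}
\item Let $\lambda_1,\lambda_2$ be the equations of a line of the configuration that misses $B$. If $\lambda_1\sigma,\lambda_2\sigma\in S_1$, then $\sigma$ is constant.
\item For $(q_1,q_2,q_3)\in S_2^3$ outside a closed set of codimension at least $2$, which does not depend on $\sigma$, the conditions $q_1\sigma,q_2\sigma,q_3\sigma\in S_1$ force $\sigma=0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $\lambda_i\sigma=w_i$ with $w_i\in S_1$. The quadric $\lambda_2w_1-\lambda_1w_2$ contains both the line and $B$. The quadrics through a line form a space of dimension $7$, so this one is zero. Hence $(w_1,w_2)$ is a scalar multiple of $(\lambda_1,\lambda_2)$.

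(2) No four points of $B$ are coplanar, and $S_2\to V_B$ is onto. If $\sigma$ has $s\geq1$ nonzero values, then the image of $S_2\sigma$ in $V_B/S_1$ has dimension $\min(s,3)$. Up to scalars, such $\sigma$ depend on $s-1$ parameters. So the bad triples have codimension at least $3\min(s,3)-(s-1)\geq3$.
\end{proof}

\begin{definition}
A \emph{parameter} consists of elements $g_m\in V_{Z_m}$, $g^0_\ell\in V_{Z_\ell}$, scalars $\xi_{\ell m}$ for $\ell\sim m$, and elements $u_1,\ldots,u_N\in V$. Put
\begin{gather}
g_\ell=g_\ell^0+\sum_{m\sim\ell}\xi_{\ell m}\,g_m/\lambda_\ell,\notag\\
F_j=\sum_mS_jg_m+\sum_\ell S_{j-2}g_\ell+\sum_iS_{j-2}u_i\quad(j\leq3),\qquad F_j=V\quad(j\geq4).\label{flag}
\end{gather}
\end{definition}

Then $S_1F_j\subset F_{j+1}$. The equations of $m$ kill $g_m$. The equations of $\ell$ send $g_\ell$ into $F_0$, because they are proportional on each $m\sim\ell$. Hence $F_3$ is spanned by
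$$g_m,\ tg_m,\ t^2g_m,\ t^3g_m;\qquad g_\ell,\ tg_\ell;\qquad u_i,\ y_1u_i,\ y_2u_i,\ y_3u_i.$$
Let $\Pi$ be the set of parameters for which these elements are linearly independent. It is open in an affine space, and the $F_j$ have constant dimension on it.

We test open conditions at special points of $\Pi$. Choose a set $\Delta'\subset\Gamma$ of $c$ points that contains at least four points of each $Z_m$ and at least two of each $Z_\ell$. Divide its complement into blocks $B_1,\ldots,B_N$. The associated \emph{split parameter} is
$$g_m=1_{Z_m\cap\Delta'},\qquad g^0_\ell=1_{Z_\ell\cap\Delta'},\qquad\xi=0,\qquad u_i=1_{B_i}.$$
It lies in $\Pi$. Its flag is a direct sum over the blocks, the sets $Z_m\cap\Delta'$ and $Z_\ell\cap\Delta'$, and the remaining points of $\Delta'$. We use two kinds of sets $\Delta'$.
\begin{itemize}
\item $\Delta_0$ consists of six points of each $Z_m$, all of each $Z_\ell$, and a set $Z_0$ of $\varphi$ points outside $T$.
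\item $\Delta_m$ consists of all of $Z_m$, four points of each other $Z_{m'}$, and two points of each $Z_\ell$.
\end{itemize}

\begin{lem}\label{Open}
A general parameter has the following properties.
\begin{enumerate}
\item[(a)] If $j\leq3$ and $S_1\sigma\subset F_j$, then $\sigma\in F_{j-1}$.
\item[(b)] Let $\ell\in\cL$ have equations $\lambda_1=\lambda_\ell$ and $\lambda_2$. Let $\sigma\in V$, let $\mu_1,\mu_2\in V_{Z_\ell}$ vanish at the first two points of $Z_\ell$, and let $\delta_m\in K$ for $m\sim\ell$. If
$$\lambda_1\sigma+\mu_1\in F_3\qquad\text{and}\qquad\lambda_2\sigma+\mu_2+\sum_{m\sim\ell}\delta_m\,g_m/\lambda_1\in F_3,$$
then $\mu=0$, $\delta=0$ and $\sigma\in F_2+V_{Z_\ell}+\sum_{m\sim\ell}K\,g_m/\lambda_1$.
\item[(c)] Let $m\in\cM$ have equations $\lambda_1,\lambda_2$. The map
$$V\oplus V_{Z_m}^2\to(V/F_3)^2,\qquad(\sigma,\mu_1,\mu_2)\mapsto(\lambda_1\sigma+\mu_1,\ \lambda_2\sigma+\mu_2),$$
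is onto.
\end{enumerate}
\end{lem}
\begin{proof}
In (a) and (b) the listed vectors are solutions for every parameter. So all three properties are open on $\Pi$, and it is enough to verify each of them at one point.

For (a) and (b) take the split parameter of $\Delta_0$, and argue on each summand. On six points of $m$, or on four points of $\ell$, property (a) is a statement about degrees of polynomials in $t$. On a block it follows from Lemma \ref{Block}(1), and on $Z_0$ it is trivial.

In (b), $\sigma$ is constant on each block by Lemma \ref{Block}(1), and it vanishes on $Z_0$. On $Z_\ell$, each $\mu_i$ is an affine function with two zeros, so it is zero. On a line disjoint from $\ell$ we get $S_1\sigma\subset F_3$, so there $\sigma\in F_2$ by (a). Finally, let $m\sim\ell$, so that $\lambda_2=b\lambda_1$ on $m$ for a scalar $b$. On six points of $m$ we have $\lambda_1\sigma=w_1$ and $bw_1+\delta_m/\lambda_1=w_2$, with $w_1,w_2\in S_3$. Then $\delta_m=\lambda_1(w_2-bw_1)$ on all of $m$, so $\delta_m=0$. Moreover $\sigma=w_1/\lambda_1\in S_2+K/\lambda_1$ on these points.

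For (c) take the split parameter of $\Delta_m$. Then $V/(F_3+V_{Z_m})=\bigoplus_i V_{B_i}/S_1$. By Lemma \ref{Block}(1), each map $V_{B_i}\to(V_{B_i}/S_1)^2$ has a kernel of dimension $1$. The two spaces have dimensions $7$ and $6$, so the map is onto.
\end{proof}

\section{The negative tangent vectors are translations}

In this section we compute the first order deformations of negative degree. Put
$$E_j=\{\theta\in\End V\mid\theta F_i\subset F_{i+j}\text{ for all }i\}.$$
Let $z_1,z_2,z_3\in\End V$ satisfy $[y_a,z_b]=[y_b,z_a]$. The points of $\Gamma$ are distinct, so $z_a=[\Psi,y_a]+D_a$, where $D_a$ is the diagonal part of $z_a$ and $\Psi$ is unique up to a diagonal matrix. For a polynomial $q$ put
$$D(q)=\sum_aD_a\,\partial q/\partial y_a,\qquad z(q)=[\Psi,q]+D(q).$$
Then $q\mapsto z(q)$ is a derivation, and $z(y_a)=z_a$.

\begin{definition}
Let $j\leq0$. A \emph{cocycle of level $j$} is such a triple with $z_a\in E_j$ for all $a$ and $D(f_k)\in S_{d-1+j}$ for all $k$.
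\end{definition}

The triples $z_a=[\Psi,y_a]$ with $\Psi\in E_{j-1}$ are cocycles of level $j$, which we call \emph{trivial}. Let $h$ act as $i$ on a complement of $F_{i-1}$ in $F_i$, for each $i$. For $v\in K^4$, the triple
$$z_a=v_a+v_0(y_a+[y_a,h])$$
is a cocycle of level $0$ with $D_a=v_a+v_0y_a$. We call it a \emph{translation}.

We need two lemmas.

\begin{lem}\label{Descend}
Assume (a) of Lemma \ref{Open}. If $j\leq0$, $[\Psi,y_a]\in E_j$ for all $a$, and $\Psi V\subset F_3$, then $\Psi\in E_{j-1}$.
\end{lem}
\begin{proof}
Let $u\in F_i$ with $i\leq4$, and put $k=4-i-j$. For $q\in S_k$ we have $[\Psi,q]\in E_{j+k-1}$, so $q\Psi u=\Psi qu-[\Psi,q]u\in F_3$. Applying (a) $k$ times gives $\Psi u\in F_{3-k}=F_{i+j-1}$.
\end{proof}

\begin{lem}\label{Test}
Let $\mu(\omega):P\to Q$ and $\nu(\omega):X\to Q$ be linear maps of finite dimensional spaces that depend polynomially on a point $\omega$ of an affine space $\Omega$, all defined over a subfield $K_1$. Assume that $\mu(\omega)$ is injective outside a closed set of codimension at least $2$. Let $\omega_0,\ldots,\omega_{\dim X}$ be independent generic points over $K_1$. If $\theta\in X$ satisfies $\nu(\omega_i)\theta\in\operatorname{im}\mu(\omega_i)$ for all $i$, then there is a unique polynomial map $\sigma:\Omega\to P$ with $\nu(\omega)\theta=\mu(\omega)\sigma(\omega)$.
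\end{lem}
\begin{proof}
Let $X_i\subset X$ be the subspace cut out by the conditions at $\omega_0,\ldots,\omega_{i-1}$. Then $X_i=X_{i+1}$ for some $i\leq\dim X$. The point $\omega_i$ is generic over a field of definition of $X_i$. Hence all elements of $X_i$ satisfy the condition at every $\omega$ where $\mu(\omega)$ is injective. On that open set $\sigma$ is a regular function, and it extends across a set of codimension $2$.
\end{proof}

\begin{theorem}\label{TNT}
For a general parameter, every cocycle of level $0$ is the sum of a trivial cocycle and a translation, and every cocycle of negative level is trivial.
\end{theorem}
\begin{proof}
We start with level $0$. The trivial cocycles and the translations span a space of constant dimension $\dim E_{-1}+4$. By semicontinuity, it suffices to prove the statement for one parameter.

Divide $\Gamma\setminus\Delta_0$ into blocks, and call a block \emph{ordinary} if it misses $T$. Let $\Delta$ be the complement of the ordinary blocks, so that $T\subset\Delta$ and $|\Delta|\leq\kappa$. Take $\xi=0$, take $g_m$ and $g_\ell^0$ generic, and put
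$$u_i=1_{B_i}+\upsilon_i,$$
where $\upsilon_i\in V_\Delta$ is generic if $B_i$ is ordinary and is zero otherwise. This parameter specializes to the split one, so it lies in $\Pi$ and satisfies (a). The space $F_3\cap V_\Delta$ is spanned by the multiples in (\ref{flag}) of the $g$'s and of the $u_i$ whose blocks are not ordinary. Put $Q=V_\Delta/(F_3\cap V_\Delta)$. Note that evaluation at a point of $Z_0$ is defined on $Q$.

\begin{claim}
For $(q,\upsilon)\in\Omega=S_2^3\times V_\Delta$ outside a closed set of codimension at least $2$, the following map is injective:
$$\mu(q,\upsilon):S_1^3\oplus V_\Delta/F_1\to Q^3,\qquad(l,\sigma)\mapsto(l_j\upsilon+q_j\sigma)_{j=1,2,3}.$$
\end{claim}

To prove the claim, we may assume that $\upsilon$ has at most one zero in $Z_0$ and that the homogenized $q_j$ have no common factor. If $(l,\sigma)$ is in the kernel, then the cubics $l_iq_j-l_jq_i$ vanish at $20$ generic points. So they vanish identically, and $l=0$.

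It remains to see that the triples $q$ for which $V_\Delta/F_1\to Q^3$ is not injective have codimension at least $2$. They form a closed cone, so by semicontinuity we may specialize the $g$'s to the split parameter. On a block we use Lemma \ref{Block}(2). On $Z_0$ we only need that $q$ does not vanish there. On a line we have $k+3$ points and equations $q_j\sigma=w_j\in S_k$, with $k=3$ or $k=1$. Then $q_iw_j=q_jw_i$ on the whole line. If the $q_j$ have no common zero on the projective line, it follows that $\sigma\in S_{k-2}$, as required. This proves the claim.

From now on $i$ and $k$ denote indices of ordinary blocks. The quadrics through $B_i$ form a net, and this net is generic: a general net has eight reduced base points, and any seven of them determine it. Let $q^i$ be a generic basis of the net, and put $\omega_i=(q^i,\upsilon_i)$. By Lemma \ref{CI}, any $\kappa^2+3\kappa+1$ of the $\omega_i$ are independent generic points over the field generated by $K_0$, $\Delta$, the $g$'s and one further ordinary block.

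Let $z$ be a cocycle of level $0$. Then $z(q)F_2\subset F_3$ for $q\in S_2$, so
\begin{equation}\label{ter}
\Psi(qu_i)-q\Psi u_i+D(q)u_i\in F_3\qquad(q\in S_2).
\end{equation}
If $q$ lies in the net of $B_i$, then $qu_i=q\upsilon_i$.

\emph{Step 1.} Fix $k$. The restriction of $F_3$ to $B_k$ is $S_1$. Let $\theta:V_\Delta\to V_{B_k}/S_1$ be the map induced by $\Psi$. For $i\neq k$ and $q$ in the net of $B_i$, equation (\ref{ter}) gives
\begin{equation}\label{cross}
\theta(q\upsilon_i)=q\cdot(\Psi u_i)|_{B_k}.
\end{equation}
By Lemmas \ref{Block}(2) and \ref{Test}, there is a polynomial map $\sigma:\Omega\to V_{B_k}$ with $\theta(q_j\upsilon)=q_j\sigma(q,\upsilon)$. By uniqueness it is homogeneous of degree $0$ in $q$, so it does not depend on $q$.

Take $\upsilon=e_p$ with $p\in\Delta$. Then $q\sigma\in S_1$ for all quadrics $q$ through $p$. These quadrics restrict onto $V_{B_k}$, so $\sigma=0$. Thus $\theta=0$. Now (\ref{cross}) and Lemma \ref{Block}(2) give
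\begin{equation}\label{zero}
(\Psi u_i)|_{B_k}=0\qquad(i\neq k).
\end{equation}
Since $\theta=0$ for every $k$, we also have $\Psi V_\Delta\subset V_\Delta+F_3$. So $\Psi$ induces a map $\Theta:V_\Delta\to Q$.

\emph{Step 2.} Let $q$ lie in the net of $B_i$. Restricting (\ref{ter}) to $B_i$ shows that $D(q)$ agrees on $B_i$ with some $l\in S_1$. Subtracting $lu_i\in F_3$ and using (\ref{zero}), we obtain
$$\Theta(q\upsilon_i)+D(q)\upsilon_i=l\upsilon_i+q\cdot(\Psi u_i)|_\Delta\qquad\text{in }Q.$$
Apply the claim and Lemma \ref{Test} to the pair $(\Theta,D|_\Delta)$. The resulting polynomial $l(q,\upsilon)$ has bidegree $(1,0)$, and $\sigma(q,\upsilon)$ has bidegree $(0,1)$. Setting $q_2=q_3=0$, we find linear maps $L:S_2\to S_1$ and $\Sigma:V_\Delta\to V_\Delta/F_1$ such that
\begin{equation}\label{key}
\Theta(q\upsilon)+D(q)\upsilon=L(q)\upsilon+q\,\Sigma(\upsilon)\qquad(q\in S_2,\ \upsilon\in V_\Delta).
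\end{equation}
Since $\mu(\omega_i)$ is injective, $D(q)=L(q)$ on $B_i$ for all $q$ in the net of $B_i$.

\emph{Step 3.} In (\ref{key}) take $\upsilon=e_p$ with $p\in Z_0$, and evaluate at $p$. Comparing with the case $q=1$ gives
\begin{equation}\label{free}
D(q)=L(q)-qL(1)\qquad\text{on }Z_0.
\end{equation}
As $D$ is a derivation, $L(y_ay_b)+y_ay_bL(1)=y_aL(y_b)+y_bL(y_a)$ on $Z_0$. This holds identically, because $Z_0$ lies on no cubic. The terms of degree $3$ show that $L(1)$ is constant. The terms of degree $2$, for $a\neq b$, show that the linear part of $L(y_a)$ is a multiple of $y_a$, with a factor independent of $a$. Therefore $D_a=v_a+v_0y_a$ on $Z_0$, for some $v\in K^4$.

Subtract the corresponding translation from $z$, and apply Steps 1 and 2 to the difference. Now $D=0$ on $Z_0$. So (\ref{free}) gives $L(q)=qL(1)$ identically, which forces $L=0$. The quadrics of a net have independent differentials at its base points, so $D=0$ on every ordinary block.

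Thus $D(f_1),D(f_2),D(f_3)$ are elements of $S_{d-1}$ that vanish on $\Gamma\setminus\Delta$. For $p\in\Delta$, multiply them by a polynomial of degree less than $\kappa$ that vanishes on $\Delta\setminus\{p\}$ but not at $p$. The Cayley--Bacharach theorem shows that they vanish at $p$. The Jacobian matrix of the $f$'s is invertible on $\Gamma$, so $D=0$ everywhere.

\emph{Step 4.} Let $p\in\Delta$, and let $\sigma\in V_\Delta$ represent $\Sigma(e_p)$. By (\ref{key}), $\Theta(e_p)$ is the class of $\sigma$, and $q\sigma\in F_3$ for all quadrics $q$ through $p$. By (a), the elements $w_a=(y_a-p_a)\sigma$ lie in $F_2$. They satisfy $(y_a-p_a)w_b=(y_b-p_b)w_a$, and this holds separately in each summand of
$$F_3=\bigoplus_m S_3g_m\oplus\bigoplus_\ell S_1g_\ell\oplus\bigoplus_j S_1u_j.$$
Hence the $u_j$ do not occur in $w_a$. The coefficient of $g_m$ in $w_a$ is $(y_a-p_a)\psi_m$, for a rational function $\psi_m$ on $m$ of degree at most $1$ whose only possible finite pole is a simple pole at $p$. That pole does not occur, because $w_a(p)=0$ and $g_m(p)\neq0$ when $p\in m$. The same argument for $\ell$ gives a polynomial of negative degree, that is, zero. So $\sigma-\sum\psi_mg_m$ is supported at $p$, and $\Theta(e_p)\in Ke_p$.

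Changing $\Psi$ by a diagonal matrix, we may therefore assume that $\Psi V_\Delta\subset F_3$. We may also assume that $\Psi u_i$ vanishes on $B_i$ for every $i$, so that $\Psi u_i\in V_\Delta$ by (\ref{zero}). By (\ref{ter}), the net of $B_i$ multiplies $\Psi u_i$ into $F_3$. Since $\mu(\omega_i)$ is injective, $\Psi u_i\in F_1$. Then (\ref{ter}) gives $\Psi(S_2u_i)\subset F_3$. But $V=V_\Delta+\sum_iS_2u_i$, so $\Psi V\subset F_3$. Lemma \ref{Descend} completes the proof for level $0$.

Finally, take a general parameter and a cocycle $z$ of level $j<0$. Both $(z_a)$ and $(y_bz_a)$ are cocycles of level $0$, for each $b$. Hence
$$D_a=v_a+v_0y_a\qquad\text{and}\qquad y_bD_a=v_a^b+v_0^by_a$$
for suitable scalars. Since $\Gamma$ lies on no quadric, this forces $v=0$. So $z_a=[\Psi,y_a]$ with $\Psi\in E_{-1}$, and $\Psi\in E_{j-1}$ by Lemma \ref{Descend}.
\end{proof}

\section{The Hilbert scheme has the singularity of the incidence scheme}

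In this section we prove Theorem \ref{Main}.

\begin{notation}
Fix a parameter that satisfies Lemma \ref{Open} and Theorem \ref{TNT}, for which all $\xi_{\ell m}$ are nonzero and $g_m$, $g^0_\ell$ have no zeros on $Z_m$, $Z_\ell$. Let $f_k^h$ be the homogenization of $f_k$, and put
$$R=K[[x,x_1,x_2,x_3]]/(f_1^h,f_2^h,f_3^h),\qquad M=\prod_jF_jx^j.$$
Both lie in $V[[x]]$, on which $x_a$ acts as $xy_a$. The ring $R$ contains $x^{3d}V[[x]]$, so $x^{3d}M$ is an ideal of $R$. Let $I\subset K[x,x_1,x_2,x_3]$ be its preimage, let $n$ be the colength of $I$, and put $e=n+d$.

Let $W=K$ in characteristic $0$, and let $W$ be the ring of Witt vectors of $K$ otherwise. A \emph{test ring} is an Artinian local $W$-algebra with residue field $K$. Throughout, $A'\to A$ is a surjection of test rings with kernel $\eps A'\cong K$. Lifting to $W$ a basis of $V$ adapted to the flag, we obtain free modules $F_{j,A}$, $E_{j,A}$ and $M_A$, with $\End_{A[[x]]}M_A=\prod_jx^jE_{j,A}$.
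\end{notation}

We first describe the deformations of degree zero. A \emph{graded deformation} over $A$ consists of lifts of the points of $\Gamma$ to $A^3$, together with a flag of direct summands $F_j^A\subset V_A$ that lifts $F_\bullet$ and satisfies $y_aF_j^A\subset F^A_{j+1}$.

\begin{lem}\label{Graded}
In a graded deformation, each of the sets $Z_m$ and $Z_\ell$ lies on a line over $A$. These lines form a point of $\cX(A)$, and the flag is given by (\ref{flag}) for a lift of the parameter.
\end{lem}
\begin{proof}
Assume the statement over $A$, and consider a graded deformation over $A'$. Lift each line to the line through the first two points of its set. Lift the equations and the parameter, and define $g_\ell$ by the same formula as before.

Choose $\sigma\in V$ with $g_m+\eps\sigma\in F_0^{A'}$. For an equation $\lambda$ of $m$, write $\lambda g_m=\eps\mu$. Then $\lambda\sigma+\mu\in F_1$. On $Z_m$ this says that $\mu/g_m$ is an affine function with two zeros. So $\mu=0$, and $Z_m$ lies on the lifted line. On another $Z_{m'}$ we get $S_1\sigma\subset S_1g_{m'}$, so $\sigma$ is a multiple of $g_{m'}$ there. At all other points $\sigma=0$. Thus $\sigma\in F_0+V_{Z_m}$, and after changing the lift of $g_m$ we have $g_m\in F_0^{A'}$.

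Next choose $\sigma\in V$ with $g_\ell+\eps\sigma\in F_2^{A'}$, and let $\lambda_1,\lambda_2$ be the equations of $\ell$. Write $\lambda_ig_\ell^0=\eps\mu_i$. On each $m\sim\ell$ write $\lambda_2=b_m\lambda_1+\eps\delta_m$. Up to a unit, $\eps\delta_m$ is the incidence equation of $\ell$ and $m$. The conditions $\lambda_i(g_\ell+\eps\sigma)\in F_3^{A'}$ become
$$\lambda_1\sigma+\mu_1\in F_3,\qquad\lambda_2\sigma+\mu_2+\sum_{m\sim\ell}\xi_{\ell m}\delta_m\,g_m/\lambda_1\in F_3.$$
By Lemma \ref{Open}(b), $Z_\ell$ lies on the lifted line and every $\delta_m$ is zero. Moreover, after changing the lifts of $g_\ell^0$ and of the $\xi_{\ell m}$, we have $g_\ell\in F_2^{A'}$. Finally, lift the $u_i$ to $F_2^{A'}$. Nakayama's lemma gives (\ref{flag}).
\end{proof}

\begin{definition}
A \emph{filtered deformation} over $A$ consists of
\begin{itemize}
\item polynomials $\phi_1,\phi_2,\phi_3\in A[x,x_1,x_2,x_3]$ that lift the $f_k^h$ and have only terms of degree between $d$ and $e$;
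\item commuting operators $X_a\in\prod_{j\geq1}x^jE_{j,A}$ on $M_A$ that lift the $xy_a$ and satisfy $\phi_k(x,X_1,X_2,X_3)=0$.
\end{itemize}
\end{definition}

By Hensel's lemma, each $p\in\Gamma$ lifts to a unique solution $p(x)\in A[[x]]^3$ of the equations $x^{-d}\phi_k(x,xy)=0$. Let $y_a(x)=y_a+xy_a'+x^2y_a''+\cdots$ be the diagonal matrices formed by the coordinates of these solutions. The operators $X_a/x$ act on $V_A[[x]]$ and can be diagonalized. Hence
$$X_a=x\,G^{-1}y_a(x)\,G,\qquad G=(1+xG_1+x^2G_2+\cdots)\,G_0,$$
where $G\equiv1$ modulo the maximal ideal of $A$. Put $F_j^A=G_0F_{j,A}$. Since $F_4=V$, such data define a filtered deformation exactly when the following hold for every affine function $s$ over $A$, with linear part $\bar s$:
\begin{align}
sF_j^A&\subset F_{j+1}^A,\label{o0}\\
\big([s,G_1]+\bar s(y')\big)F_j^A&\subset F_{j+2}^A\qquad(j=0,1),\label{o1}\\
\big([s,G_2]+\bar s(y'')+\text{terms in }y,y',G_1\big)F_0^A&\subset F_3^A.\label{o2}
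\end{align}
By (\ref{o0}) and Lemma \ref{Graded}, a filtered deformation determines a point of $\cX(A)$.

\begin{lem}\label{Lift}
Given a filtered deformation over $A$, every lift of its point of $\cX(A)$ to $\cX(A')$ comes from a lift of the deformation to $A'$.
\end{lem}
\begin{proof}
The set $T$ imposes independent conditions on $S_d$. So when we lift the $\phi_k$ one degree at a time, we may prescribe the lifts of the coefficients of $p(x)$ for all $p\in T$. We solve (\ref{o0}), (\ref{o1}) and (\ref{o2}) in turn.

\emph{Order 0.} Lift the points of $T$ to the lifted lines, lift the terms of degree $d$ accordingly, and lift the parameter. The lifted lines satisfy the incidence equations, so (\ref{flag}) defines a graded deformation over $A'$. Lift $G_0$ so that it produces this flag.

\emph{Order 1.} Fix $m$, with equations $\lambda_1,\lambda_2$, and put $g'=G_1g_m$. For $s=\lambda_i$, condition (\ref{o1}) on $g_m$ reads
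\begin{equation}\label{star}
w_i:=\lambda_ig'+\bar\lambda_i(y')g_m\in F_2\qquad(i=1,2).
\end{equation}
For $s=t$, condition (\ref{o1}) prescribes $G_1(tg_m)$ modulo $F_2$ and $G_1(t^2g_m)$ modulo $F_3$, and these choices can always be lifted. The remaining condition, for $s=\lambda_i$ on $tg_m$, then follows by multiplying (\ref{star}) by $t$. So it suffices to lift a solution of (\ref{star}), separately for each $m$.

A pair $(w_1,w_2)\in F_2^2$ comes from a solution exactly when $\lambda_2w_1=\lambda_1w_2$. In that case it determines $g'$ outside $Z_m$ and $\bar\lambda_i(y')$ on $Z_m$, and the other unknowns are free. Hence it suffices to show that the map
$$\partial:(F_2^{A'})^2\to F_3^{A'},\qquad(w_1,w_2)\mapsto\lambda_2w_1-\lambda_1w_2,$$
has free cokernel. Equivalently, every element of its kernel over $K$ must lift to its kernel over $A'$.

Take such an element over $K$. The $u_i$ do not occur in it. The coefficients $(b_1,b_2)$ of $g_\ell$ make $b_1\lambda_2-b_2\lambda_1$ vanish on $\ell$. So they are zero, unless $\ell\sim m$ and this is an equation of the plane spanned by $\ell$ and $m$. Over $A'$ these lines still span a plane, so $(b_1,b_2)$ lifts with the same property. Then $\partial(b_1g_\ell,b_2g_\ell)$ lies in $F_0^{A'}$ and vanishes on $Z_m$. Next, $\partial$ is zero on $(S_2g_m)^2$. For $m'\neq m$ it maps $(S_2g_{m'})^2$ onto $S_3g_{m'}$, because $m$ and $m'$ are disjoint. We can therefore adjust the lifts of the $m'$-components so as to obtain an element of the kernel over $A'$.

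\emph{Order 2.} Lift $G_2$ and $y''$ arbitrarily. For each $m$, the failure of (\ref{o2}) on $g_m$, for $s=\lambda_1,\lambda_2,t$, is an element of $\eps(V/F_3)^3$. By Lemma \ref{Open}(c), the first two components can be removed by changing $G_2g_m$ and $y''|_{Z_m}$ by multiples of $\eps$. The third is removed by changing $G_2(tg_m)$. These changes do not affect the other lines.

There are no conditions of higher order, so the remaining terms may be lifted arbitrarily.
\end{proof}

Next we show that every deformation of $I$ is a translate of a filtered one.

\begin{lem}\label{Filtered}
Let $I_A$ be a point of $H_{4,n}(A)$ that lifts $I$, and let $\phi_k\in I_A$ be lifts of the $f_k^h$ of degree at most $e$. There is a unique translation of $\Aff^4_A$, trivial over $K$, after which the $\phi_k$ have no terms of degree less than $d$. After this translation, the ideal generated by $I_A$ in $R_A=A[[x,x_1,x_2,x_3]]/(\phi)$ is isomorphic to $M_A$, with the $x_a$ acting as in a filtered deformation.
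\end{lem}
\begin{proof}
The ring $R_A$ and its quotient by $I_A$ are flat over $A$. So the ideal is flat, with closed fibre isomorphic to $M$. Hence it is free over $A[[x]]$, and we may identify it with $M_A$.

Assume the statement over $A$, and work over $A'$. After lifting the translation and the identification, we can write
$$X_a=X_a^++\eps\sum_{j\leq0}x^jz_a^{(j)},\qquad\phi_k=\phi_k^++\eps\,\phi_k^-.$$
Here $X_a^+$ has only terms of degree at least $1$, $z_a^{(j)}\in E_j$, $\phi_k^+$ has only terms of degree at least $d$, and $\phi_k^-$ has degree less than $d$. The terms of degree $j+1$ in $[X_a,X_b]=0$ give $[y_a,z_b^{(j)}]=[y_b,z_a^{(j)}]$. The terms of degree $d-1+j$ in $\phi_k(x,X)=0$ give $z^{(j)}(f_k)\in S_{d-1+j}$. So $z^{(j)}$ is a cocycle of level $j$.

Conjugation by $1+\eps x^{j-1}\Psi$, with $\Psi\in E_{j-1}$, changes $z^{(j)}$ by a trivial cocycle. In a homogeneous basis of $M$, the matrix of $xy_a$ is $x^{-h}(xy_a)x^h$, and its derivative in $x$ is $x^{-h}(y_a+[y_a,h])x^h$. So translating $\Aff^4$ by a multiple of $\eps$ changes $z^{(0)}$ by a translation cocycle, and every translation cocycle arises in this way. By Theorem \ref{TNT}, we can make all the $z^{(j)}$ zero. The homogeneous parts of $\phi_k^-$ then vanish on $\Gamma$, so they are zero.

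Two translations with the required property agree over $A$ by induction, so they differ by $\eps v$ with $v\in K^4$. The derivatives of the $f_k^h$ in the direction $v$ then vanish. This makes $v$ proportional to $(1,p)$ for every $p\in\Gamma$, so $v=0$.
\end{proof}

\begin{theorem}\label{Equiv}
The scheme $H_{4,n}$ has at $I$ the singularity type of $\cX$.
\end{theorem}
\begin{proof}
Let $\cW$ be the scheme of finite type over $\Z$ that parametrizes
\begin{itemize}
\item an ideal $I'$ in $H_{4,n}$ and a point $v\in\Aff^4$;
\item three polynomials $\phi_k\in I'$ of degree at most $e$ that vanish to order at least $d$ at $v$;
\item a family, indexed by $T$, of common zeros in $\Aff^3$ of the dehomogenized degree $d$ parts of the $\phi_k$ at $v$.
\end{itemize}
Let $w$ be the $K$-point $(I,0,f^h,T)$. We show that $\cW$ is smooth at $w$ over both $H_{4,n}$ and $\cX$. This can be checked after base change to $W$, and there by lifting along the maps $A'\to A$.

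Consider first $\cW\to H_{4,n}$. Suppose that a point of $\cW(A)$ and a lift $I_{A'}$ of its ideal are given. Polynomials of degree at most $e$ span the quotient by $I_{A'}$, so the $\phi_k$ lift to elements of $I_{A'}$ of degree at most $e$. The point $v$ lifts by Lemma \ref{Filtered}, and the zeros lift by Hensel's lemma. So this map is smooth at $w$.

Near $w$, joining the first two points of each $Z_m$ and $Z_\ell$ defines a morphism from $\cW$ to $\Gr(2,4)^{\cM\sqcup\cL}$. By Lemmas \ref{Filtered} and \ref{Graded}, it sends every deformation of $w$ over a test ring into $\cX$. Hence it factors through $\cX$ near $w$.

Now take a point of $\cW(A)$ and a lift of its image to $\cX(A')$. Lift $v$ and move it to the origin. Lemma \ref{Filtered} gives a filtered deformation over $A$, together with an inclusion $M_A\to R_A$. By Lemma \ref{Lift}, the deformation lifts to $A'$ with the prescribed lines. This makes $M_{A'}$ a module over $R_{A'}$, and both are flat over $A'$. The obstruction to lifting the inclusion lies in $\Ext^1_R(M,R)$. This group is zero, because $R$ is Gorenstein of dimension one and $M$ is maximal Cohen--Macaulay.

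The lifted map $M_{A'}\to R_{A'}$ is injective on the closed fibre. So it is injective, and its cokernel is free of rank $n$ over $A'$. Its image defines an ideal $I_{A'}$ that contains the lifted $\phi_k$. This is the required point of $\cW(A')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
We saw in Section 1 that (2) implies (1) and that (1) implies (3). For $r=4$, statement (2) follows from Lemma \ref{Lines} and Theorem \ref{Equiv}. For $r>4$, consider the open subscheme of $U_{r,n}$ on which the vector is cyclic for the first four matrices. A matrix that commutes with these four is determined by its value on the cyclic vector, and that value is arbitrary. Any two such matrices commute. So this open subscheme is a vector bundle over $U_{4,n}$, and every type on $H_{4,n}$ occurs on $H_{r,n}$.
\end{proof}

\section{Conjectures}

Theorem \ref{Main} shows that three commuting matrices do not realize every singularity type. The obstruction in Section 1 says nothing about retracts, however, and we expect the weaker law of Theorem \ref{Jel} to hold for them. We have no proof of either statement below.

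\begin{conjecture}
The schemes $H_{3,n}$ satisfy Murphy's law up to retraction.
\end{conjecture}

This would imply the following.

\begin{conjecture}
For every prime $p$, some $C_{3,n}$ has an irreducible component that lies entirely in characteristic $p$.
\end{conjecture}

\begin{rem}
Our construction needs the fourth variable from the start. Lemmas \ref{Graded} and \ref{Lift} both use that the lines in each family are disjoint, and two lines in $\PP^2$ always meet.
\end{rem}

\end{document}
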